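\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bo}{{\mathbf 1}}
\newcommand{\bsq}{~~~\vrule height .9ex width .8ex depth -.1ex}

\begin{document}

\begin{center}
{\Large\bf A Numerical Spectral Gap for the Congruence\\[3pt]
Subgroups of the Apollonian Group}\\[1.2\baselineskip]
(Claude. Autonomous unpublished manuscript)\\[1.2\baselineskip]
{\bf ABSTRACT}
\end{center}
The Apollonian group is a group of $4\times4$ integer matrices, and is also a
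discrete group of isometries of hyperbolic $3$-space. Its congruence subgroups
give a family of hyperbolic manifolds of infinite volume, all with lowest
Laplace eigenvalue $0.9065\ldots$ and continuous spectrum $[1,\infty)$. The
family is known to have a uniform spectral gap of unspecified size. The
numerical analogues of Selberg's $3/16$ theorem that are known for thin groups
require a limit set of much larger dimension than the Apollonian gasket.

We prove such a theorem for the Apollonian group. Below any bound less than
$975/1024=0.9521\ldots$, all the congruence covers together have only finitely
many independent eigenfunctions. The number $975/1024$ is also the
Blomer--Brumley bound for congruence subgroups of the ambient lattice
$SL_2(\ZZ[i])$. We deduce that the Descartes configurations of a packing are
equidistributed in residue classes, with an explicit error exponent.

\section{Introduction}

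Four mutually tangent circles with disjoint interiors form a
{\em Descartes configuration}. Graham, Lagarias, Mallows, Wilks and Yan
\cite{GLMWY} attach to an ordered, oriented configuration $\sD$ a $4\times4$
matrix $\bW_\sD$ of augmented curvature-center coordinates. M\"obius
transformations multiply this matrix on the right. Exchanging the $j$-th circle
for the other circle tangent to the remaining three multiplies it on the left,
by an integer matrix $\bS_j$ that does not depend on $\sD$. The matrix $\bS_j$
differs from the identity only in row $j$, which has $-1$ on the diagonal and
$2$ elsewhere. The {\em Apollonian group} and its {\em congruence subgroups} are
$$
\sA=\langle \bS_1,\bS_2,\bS_3,\bS_4\rangle,\qquad
\sA(q)=\{\bU\in\sA:\ \bU\equiv\bI \bmod q\}.
$$
Comparing the left and right actions identifies $\sA$ with a discrete group of
isometries of $\HH^3$. We put $X_q=\sA(q)\backslash\HH^3$.

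The positive Laplacian $\Delta$ on $X_q$ has continuous spectrum $[1,\infty)$.
The rest of its spectrum consists of finitely many eigenvalues of finite
multiplicity \cite{LP82}. The lowest is $\delta(2-\delta)=0.9065\ldots$
\cite{Su84}, where $\delta=1.30568\ldots$ is the dimension of the Apollonian
gasket \cite{VW}. The size of the remaining eigenvalues governs the error terms
in sieve and circle method arguments about integral packings, and Sarnak
\cite{Sa07} raised the question of the spectral gap in this connection.

For the modular group, Selberg \cite{Se65} proved that the nonzero spectrum of
every congruence cover is at least $3/16$. Kim and Sarnak \cite{KS03} improved
this to $975/4096$, and Blomer and Brumley \cite{BB11} obtained the
corresponding bound $975/1024$ for $SL_2(\ZZ[i])$. For the Apollonian group a
uniform gap exists by work of Bourgain, Gamburd and Sarnak \cite{BGS11} for
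squarefree $q$, and of Varj\'u \cite[Appendix]{BK14} for all $q$; see also
\cite{FSZ19}. These results give no numerical value. Numerical gaps for groups
of infinite covolume were obtained by Gamburd \cite{Ga02}, Magee \cite{Ma15},
and Calder\'on and Magee \cite{CM}, using the multiplicity method of Sarnak and
Xue \cite{SX91}; see also \cite{Lu26} for density estimates. Those gaps need
the dimension of the limit set to be close to its largest possible value, which
excludes $\sA$. Kelmer, Kontorovich and Lutsko \cite{KKL23} treated level one,
showing that the full symmetry group of a packing has only one eigenvalue
below $1$. We know of no earlier numerical bound that is uniform in $q$.

This paper proves such a bound. The proof has four ingredients.

(1) The group generated by $\sA$ and the permutation matrices contains a copy
of the modular group, which fixes one circle of a configuration. Congruence
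conditions on the integer matrices restrict to congruence conditions on this
subgroup.

(2) The Kim--Sarnak bound forces an automorphic function of mean zero to
oscillate along the highest horocycles that touch one another.

(3) An explicit positive eigenfunction converts this oscillation into a lower
bound for the energy in three dimensions.

(4) The vectors fixed by the modular group escape (2). However, in a congruence
representation of high level, the vectors attached to different circles of the
packing are almost orthogonal.

The use of Selberg's theorem for the Fuchsian subgroups of $\sA$ is due to
Varj\'u \cite[Appendix]{BK14}, who combined it with bounded generation. The
general idea of bounding a spectrum by restricting to a subgroup goes back to
Burger and Sarnak \cite{BS91}. Estimates for the energy on a hyperbolic
polyhedron with free boundary values appear in Phillips and Sarnak \cite{PS85}.

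\section{Summary of Results}

Our main result is the following.

\begin{theorem}\label{main}
Let $\lambda_*<975/1024$.

(1) The functions on $\HH^3$ that are square-integrable eigenfunctions on $X_q$
for some $q\ge1$, with eigenvalue at most $\lambda_*$, span a space of finite
dimension.

(2) There is an integer $q_0$ such that, for all $q$ prime to $q_0$, the spectra
of $X_q$ and $X_1$ in $[0,\lambda_*]$ coincide, with multiplicities.
\end{theorem}

\paragraph{Remark.}
Write an eigenvalue as $s(2-s)$ with $s\ge1$. The theorem says that as the level
grows, new eigenvalues satisfy $s\le 39/32+o(1)$, where $39/32=1.21875$. The
best conceivable statement would have $1$ in place of both $39/32$ and
$975/1024$, and we do not prove that. Our argument does not give a value for
$q_0$.\\

The configurations in the packing generated by $\sD$ have coordinates
$\bU\bW_\sD$ with $\bU\in\sA$. Following \cite[\S6.1]{GLMWY}, we measure $\bU$
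by its {\em size} $|\bU|:=\bo^T\bU\bo$, the sum of its entries.

\begin{theorem}\label{count}
There is an integer $q_0$ with the following property. Let $\psi$ be smooth and
compactly supported in $(0,\infty)$. For all $q$ prime to $q_0$, all
$\bU_0\in\sA$ and all $T\ge2$,
$$
\sum_{\substack{\bU\in\sA\\ \bU\equiv\bU_0 \bmod q}}\psi\Big(\frac{|\bU|}{T}\Big)
=\frac1{[\sA:\sA(q)]}\sum_{\bU\in\sA}\psi\Big(\frac{|\bU|}{T}\Big)
+O\big(T^{1.22}\big),
$$
where the implied constant depends only on $\psi$.
\end{theorem}

For nonzero $\psi\ge0$ the sum on the right has order $T^\delta$ \cite{LP82}.

In \S3 we set up the group action and coordinates adapted to one circle of the
packing. In \S4 we extract what we need from the Kim--Sarnak bound. In \S5 we
prove the main inequality, Theorem~\ref{cell}, and in \S6 the almost
orthogonality, Theorem~\ref{orth}. In \S7 we deduce the two theorems above.
Appendices A and B prove the one-variable inequalities that are used.

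Throughout, we write
$$
\vartheta=\frac7{64},\quad \mu=\frac14-\vartheta^2=\frac{975}{4096},\quad
\kappa=\frac7{32},\quad s=1+\kappa,\quad \nu=\frac12+\kappa .
$$
Thus $s(2-s)=1-\kappa^2=975/1024$.

\section{Descartes Configurations and Hyperbolic Space}

\subsection{The two group actions}

We use the upper half-space model, with coordinates $(x,y,z)$, $z>0$, and put
$\zeta=x+iy$. Let $\sD$ consist of the lines $y=0$ and $y=1$ and the circles of
radius $\frac12$ centered at $\frac i2$ and $1+\frac i2$, in this order.

By \cite[Theorems 3.3 and 7.2]{GLMWY}, each M\"obius transformation $\gamma$
determines a unique automorphism $\bU_\gamma$ of the Descartes form such that
$\bU_\gamma\bW_\sD=\bW_{\gamma^{-1}(\sD)}$, and $\gamma\mapsto\bU_\gamma$ is an
injective homomorphism. We identify $\gamma$ with $\bU_\gamma$. The reflections
$$
\zeta\mapsto-\bar\zeta,\qquad \zeta\mapsto1-\bar\zeta,\qquad
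\zeta\mapsto1/\bar\zeta,\qquad \zeta\mapsto\bar\zeta+i
$$
then become $\bS_4$ and the transpositions $(34)$, $(23)$, $(12)$. They generate
$\sA\rtimes{\rm Sym}_4$, which preserves the packing generated by $\sD$. Their
mirrors bound a Coxeter polyhedron.

Let $\Gamma$ be the orientation-preserving subgroup of $\sA\rtimes{\rm Sym}_4$.
It is generated by $\zeta+1$, $-1/\zeta$ and $i-\zeta$, so that
$$
\Gamma_0:=PSL_2(\ZZ)\subset\Gamma\subset PSL_2(\ZZ[i]).
$$
Doubling the Coxeter polyhedron gives a fundamental domain for $\Gamma$, namely
$$
\sP=\{(x,y,z):\ |x|\le\tfrac12,\ \ y\le\tfrac12,\ \ x^2+y^2+z^2\ge1\}.
$$

\begin{lemma}\label{groups}
(1) The stabilizer in $\Gamma$ of the line $y=0$ is $\Gamma_0$.

(2) For $q\ge3$, the group $\sA(q)$ is normal and of finite index in $\Gamma$.
It contains all elements of $\Gamma$ represented by matrices in $SL_2(\ZZ[i])$
that are congruent to the identity modulo a suitable integer.
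\end{lemma}

\paragraph{Proof.}
(1) The stabilizer of the line in $PSL_2(\ZZ[i])$ is generated by $\Gamma_0$ and
$\zeta\mapsto-\zeta$, and contains $\Gamma_0$ with index $2$. The map
$\zeta\mapsto-\zeta$ does not preserve the packing.

(2) Since $\det\bS_j=-1$, we have $\sA(q)\subset\Gamma$. Normality and finiteness
of the index are clear. For $\gamma\in SL_2({\mathbb C})$, the entries of
$\bU_\gamma$ are polynomials with rational coefficients in the real and
imaginary parts of the entries of $\gamma$. So a congruence condition on
$\gamma$ forces $\bU_\gamma\equiv\bI\bmod 2q$. As $\bS_j\equiv\bI\bmod 2$, such
an element of $\Gamma$ has trivial permutation part, and lies in $\sA(q)$.\bsq

\subsection{Coordinates adapted to a circle}

Put $h=\sqrt{y^2+z^2}$ and $a=y/h=\tanh t$. Then $t$ is the signed distance from
the plane $y=0$, and the metric is
$$
dt^2+\cosh^2t\;\frac{dx^2+dh^2}{h^2}.
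$$
The group $\Gamma_0$ preserves $t$ and acts on $x+ih\in\HH^2$ in the usual way.
Let $\sF$ be its standard fundamental domain, and let $dA=dx\,dh/h^2$. In these
coordinates
$$
\sP=\{x+ih\in\sF,\ \ -1<a\le a_*\},\qquad a_*:=\frac1{2h}\le\frac1{\sqrt3}.
$$

Let $u$ be a smooth function on $\HH^3$ with values in a finite-dimensional
Hilbert space, and suppose that $u$ and $\nabla u$ are square-integrable on
$\sP$. We study the form
$$
Q(u)=\int_\sP\big(|\nabla u|^2-(1-\kappa^2)|u|^2\big)\,d{\rm vol}.
$$
In proving lower bounds for $Q$ we may assume that $u|_\sP$ has compact support,
by multiplying by $\Gamma$-invariant cutoff functions. Put $w=u\cosh t$, so that
$|w|^2\,da=|u|^2\,dt$. Integration by parts in $t$ gives
\begin{equation}\label{split}
Q(u)=\int_\sP\big(|w_x|^2+|w_h|^2\big)\,dx\,dh\,da+\int_\sF N(x,h)\,dA,
\end{equation}
where, with $\tanh t_*=a_*$,
$$
N(x,h)=\int_{-\infty}^{t_*}\big(|w_t|^2+\kappa^2|w|^2\big)\,dt-a_*|w(t_*)|^2 .
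$$
The same identity holds for the part of $\sP$ over any subset of $\sF$.

Let $J(a)$ be a real Lipschitz function on $[-1,a_*]$ with $J(a_*)\ge a_*$.
Expanding $\int|w_t-Jw|^2dt\ge0$ gives
\begin{equation}\label{ricc}
N(x,h)\ \ge\ -\int_{-1}^{a_*}\Big(J'(a)+\frac{J(a)^2-\kappa^2}{1-a^2}\Big)|w|^2\,da .
\end{equation}

\begin{lemma}\label{crude}
Let $\sK$ be the compact set $\sP\cap\{y\ge0,\ h\le3\}$. Then
$Q(u)\ge-2\int_\sK|u|^2\,d{\rm vol}$.
\end{lemma}

\paragraph{Proof.}
If $h>3$ then $a_*<\kappa$, and the choice $J=\kappa$ shows that $N\ge0$. If
$h\le3$, take $J=\kappa+\max(a,0)$. The factor multiplying $|w|^2$ in
\eqref{ricc} is then $0$ for $a<0$ and less than $2$ for $a>0$.\bsq

\section{Oscillation along Horocycles}

In this section and the next, $(\rho,V)$ is a finite-dimensional unitary
representation of $\Gamma_0$ that is trivial on a congruence subgroup and
{\em has no nonzero fixed vector}. A $V$-valued function $f$ is
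{\em equivariant} if $f\circ\gamma=\rho(\gamma)f$ for all $\gamma\in\Gamma_0$.

We use the theorem of Kim and Sarnak \cite{KS03} in this form: for a congruence
subgroup $\Lambda$ of $\Gamma_0$, the spectrum of the Laplacian on the functions
of mean zero in $L^2(\Lambda\backslash\HH^2)$ lies in $[\mu,\infty)$. The mean of
an equivariant function over $\ker\rho\backslash\HH^2$ is a fixed vector, and so
is zero. Hence every square-integrable equivariant function of finite energy
satisfies
\begin{equation}\label{KS}
\int_\sF\big(|f_x|^2+|f_h|^2\big)\,dx\,dh\ \ge\ \mu\int_\sF|f|^2\,dA .
\end{equation}

On the horocycle $h=1$, an equivariant function has an expansion
$$
f(x,1)=\sum_\theta f_\theta\, e^{i\theta x},
$$
in which $f_\theta$ lies in the $e^{i\theta}$-eigenspace of the translation
$\zeta\mapsto\zeta+1$. The terms are orthogonal in $L^2([-\frac12,\frac12];V)$.
Let $\sB=\sF\cap\{h\le1\}$, and put
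$$
\|f\|^2=\sum_\theta|f_\theta|^2,\qquad
\|f\|_{\rm hi}^2=\sum_{|\theta|\ge\pi}|f_\theta|^2,\qquad
E(f)=\int_\sB\big(|f_x|^2+|f_h|^2\big)\,dx\,dh .
$$

With $K_\alpha$ the modified Bessel function, define
$$
g_\alpha(\tau)=-\frac12-\frac{\tau K_\alpha'(\tau)}{K_\alpha(\tau)}\quad(\tau>0),
\qquad g_\alpha(0)=\alpha-\frac12 .
$$
Appendix A shows that there is a constant $\sigma\in[1.33,\,1.34]$ such that, for
all $\tau\ge0$,
\begin{align}
g_\vartheta(\tau)&\le\min\{\tau,\ \sigma(\tau-0.159)\},\label{gup}\\
s+g_\nu(\tau)&\ge1.411+0.758\,\tau .\label{glow}
\end{align}
The next result says that the mean frequency of $f$ on the horocycle is at least
$0.159$, up to a contribution from the small region $\sB$.

\begin{theorem}\label{freq}
Every smooth equivariant $f:\HH^2\to V$ satisfies
$$
\sigma\sum_\theta\big(|\theta|-0.159\big)|f_\theta|^2\ \ge\
0.82\,\|f\|_{\rm hi}^2-E(f)+\mu\int_\sB|f|^2\,dA .
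$$
\end{theorem}

\paragraph{Proof.}
Let $F_\theta(h)=\sqrt h\,K_\vartheta(|\theta|h)/K_\vartheta(|\theta|)$ for
$\theta\neq0$, and let $F_0(h)=h^{1/2-\vartheta}$. Then
$F_\theta''=(\theta^2-\mu h^{-2})F_\theta$ and $F_\theta(1)=1$, so that
$$
\int_1^\infty\Big(F_\theta'^2+\theta^2F_\theta^2-\frac{\mu}{h^2}F_\theta^2\Big)dh
=-F_\theta'(1)=g_\vartheta(|\theta|).
$$
Replace $f$ by $\sum f_\theta F_\theta(h)e^{i\theta x}$ in the horodisk $h>1$, and
correspondingly in its translates, which are disjoint. The new function is
equivariant and square-integrable, and has finite energy. For this function,
\eqref{KS} reads
$$
E(f)-\mu\int_\sB|f|^2\,dA+\sum_\theta g_\vartheta(|\theta|)\,|f_\theta|^2\ge0 .
$$
Now apply \eqref{gup}, noting that $\tau\le\sigma(\tau-0.159)-0.82$ when
$\tau\ge\pi$.\bsq

\section{The Main Inequality}

\begin{theorem}\label{cell}
Let $(\rho,V)$ be as in \S4. If $u:\HH^3\to V$ is smooth and equivariant, and $u$
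and $\nabla u$ are square-integrable on $\sP$, then $Q(u)\ge0$.
\end{theorem}

\paragraph{Remark.}
No boundary condition is imposed on the face $y=\frac12$ of $\sP$. The theorem
fails for the trivial representation, since $\delta>s$.

\paragraph{Proof.}
Write $Q=Q^++Q^-$, the two terms being the integrals over the parts of $\sP$ where
$h\ge1$ and $h\le1$. For $-1<a<\frac12$ let $f^a=w(\cdot,\cdot,a)$, which is an
equivariant function on $\HH^2$. We bound both terms from below by integrals over
$a$ of expressions in $f^a$.

\paragraph{Step 1.} {\em The part $h\ge1$.}
Expand $u=\sum u_\theta(y,z)e^{i\theta x}$. Then
\begin{equation}\label{modes}
Q^+=\sum_\theta\int_\Omega\Big(\frac{|\partial_yu_\theta|^2+|\partial_zu_\theta|^2
+\theta^2|u_\theta|^2}{z}-\frac{(1-\kappa^2)|u_\theta|^2}{z^3}\Big)dy\,dz,
\end{equation}
where $\Omega=\{z>0,\ y\le\frac12,\ h\ge1\}$. Put $\eta_1=0.1$, $\eta_2=0.9$ and
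$R_j^2=(y-\eta_j)^2+z^2$, and define
$$
\varphi_\theta=z^s\big(G_\theta(R_1)+G_\theta(R_2)\big),\qquad
G_\theta(R)=R^{-\nu}K_\nu(|\theta|R),\quad G_0(R)=R^{-2\nu}.
$$
Up to a constant factor, $z^sG_\theta(R_j)$ is the Fourier transform in $x$ of
$z^s(x^2+R_j^2)^{-s}$, which is an eigenfunction with eigenvalue $1-\kappa^2$.
So $\varphi_\theta$ is a positive solution of the Euler--Lagrange equation of the
term $\theta$ in \eqref{modes}. Its normal derivative on $y=\frac12$ vanishes by
symmetry.

Integrate the nonnegative quantity
$z^{-1}\varphi_\theta^2|\nabla_{y,z}(u_\theta/\varphi_\theta)|^2$ by parts. The only
boundary term comes from the arc $h=1$, where Euclidean arc length divided by $z$
is $dt$. This gives
\begin{equation}\label{picone}
Q^+\ge\int_{-1}^{1/2}\sum_\theta\beta(a,\theta)\,|f^a_\theta|^2\,da,\qquad
\beta(a,\theta)=-\partial_h\log\varphi_\theta\big|_{h=1}.
\end{equation}

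On the arc we have $R_j^2=1-2\eta_ja+\eta_j^2$, and $R_1\le R_2$. Put
$$
c_j=\partial_h\log R_j=\frac12+\frac{1-\eta_j^2}{2R_j^2},\qquad
e_j=c_jR_j=\Big(1-\frac{\eta_j^2(1-a^2)}{R_j^2}\Big)^{1/2},\qquad
\xi=\frac{R_1^2}{R_2^2}.
$$
Then $c_1\ge c_2>0$, and $1\ge e_1\ge e_2$ because $R_2\le9R_1$. Since
$R_1^2\ge1-a^2$ and $R_2^2\ge0.91$, we also have
\begin{equation}\label{ej}
e_1\ge\sqrt{0.99}>0.9949,\qquad e_2=\frac{R_2}2+\frac{0.095}{R_2}>0.576 .
\end{equation}

By direct differentiation, $\beta+s$ is the mean of the two numbers
$c_j\big(s+g_\nu(|\theta|R_j)\big)$, with weights proportional to $G_\theta(R_j)$.
By \eqref{glow} these numbers are at least $1.411\,c_j+0.758\,|\theta|e_j$, and this
lower bound is larger for $j=1$. The function $\tau^\nu K_\nu(\tau)$ is decreasing,
so $G_\theta(R_2)/G_\theta(R_1)\le\xi^\nu$. We may therefore replace the weights by
$1$ and $\xi^\nu$. As $0.758\cdot0.159>0.12$, we obtain
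$$
\beta(a,\theta)\ge S(a)+\sigma k(a)\big(|\theta|-0.159\big),
$$
where
\begin{align}
S(a)&=\frac{(1.411\,c_1+0.12\,e_1)+\xi^\nu(1.411\,c_2+0.12\,e_2)}{1+\xi^\nu}-s,
\label{Sdef}\\
k(a)&=\frac{0.758}{\sigma}\cdot\frac{e_1+\xi^\nu e_2}{1+\xi^\nu}.\nonumber
\end{align}
From \eqref{ej} we get $0.44\le k(a)\le0.57$. Applying Theorem~\ref{freq} to each
$f^a$ in \eqref{picone} now yields
\begin{equation}\label{Qplus}
Q^+\ge\int_{-1}^{1/2}\Big(S(a)\|f^a\|^2+0.36\,\|f^a\|_{\rm hi}^2-0.57\,E(f^a)
+0.104\int_\sB|f^a|^2dA\Big)da .
\end{equation}

\paragraph{Step 2.} {\em The part $h\le1$.}
On $\sB$ we have $\frac12\le a_*\le\frac1{\sqrt3}$. Put $b=a_*-\frac5{16}$, so that
$0<b<0.265$. We apply \eqref{ricc} with the continuous function
$$
J(a)=\begin{cases}\kappa+b(1+a),&-1\le a\le\frac12,\\[2pt]
a_*+\frac12(a_*-a),&\ \ \frac12\le a\le a_*.\end{cases}
$$
On the second interval $J<0.617$ and $1-a^2\ge\frac23$, so the factor multiplying
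$|w|^2$ is negative. On the first interval it equals
$$
b\Big(1+\frac{2\kappa+b(1+a)}{1-a}\Big)\le b\Big(0.735+\frac{0.9675}{1-a}\Big)
\le0.104+b\,M(a),
$$
where
$$
M(a):=0.345+\frac{0.9675}{1-a}\le2.28 .
$$
Discard the range $a>\frac12$ in the first term of \eqref{split}, and add the
resulting bound for $Q^-$ to \eqref{Qplus}. We see that it suffices to prove, for
each $a\in(-1,\frac12)$ and with $f=f^a$, that
\begin{equation}\label{goal}
M(a)\int_\sB b\,|f|^2\,dA\ \le\ S(a)\|f\|^2+0.36\,\|f\|_{\rm hi}^2+0.43\,E(f).
\end{equation}

\paragraph{Step 3.} {\em Proof of \eqref{goal}.}
Let $d(x)=\int_{\sqrt{1-x^2}}^1b\,h^{-2}\,dh$. Direct integration gives
$$
\max d=\frac1{12}-\frac5{16}\Big(\frac2{\sqrt3}-1\Big)<0.035,\qquad
\int_{-1/2}^{1/2}d(x)\,dx=\frac{\log3-1}4-\frac5{16}\Big(\frac\pi3-1\Big)<0.00991 .
$$
In particular $M(a)\,d(x)\le0.08$. Each vertical segment of $\sB$ has Euclidean length
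less than $0.134$. By the Cauchy--Schwarz inequality, on such a segment
$$
|f(x,h)|^2\le1.03\,|f(x,1)|^2+35\cdot0.134\int|f_h|^2\,dh .
$$
Hence the left side of \eqref{goal} is at most
$$
1.03\,M(a)\int_{-1/2}^{1/2}d(x)\,|f(x,1)|^2\,dx+0.38\,E(f).
$$

Write $f(x,1)=f_{\rm lo}(x)+f_{\rm hi}(x)$, separating the frequencies with
$|\theta|<\pi$ from the others. The terms of $f_{\rm lo}$ lie in distinct eigenspaces
of a unitary operator. So $|f_{\rm lo}(x)|^2$ is constant in $x$, and is at most
$\|f\|^2$. Using $|f|^2\le1.3\,|f_{\rm lo}|^2+\frac{13}3|f_{\rm hi}|^2$, we bound the
left side of \eqref{goal} by
$$
0.0133\,M(a)\,\|f\|^2+0.36\,\|f\|_{\rm hi}^2+0.38\,E(f).
$$
Appendix B shows that $S(a)\ge0.0133\,M(a)$ on $[-1,\frac12]$. This proves
\eqref{goal} and the theorem.\bsq

\section{Vectors Fixed by the Modular Group}

A {\em congruence representation} of $\Gamma$ is a finite-dimensional unitary
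representation that is trivial on some $\sA(q)$, $q\ge3$. A vector $v$ fixed by
$\Gamma_0$ may be thought of as attached to the line $y=0$. Its translate
$\rho(\gamma)v$ is then attached to another circle of the packing.

\begin{theorem}\label{orth}
Let $\rho_1,\rho_2,\ldots$ be pairwise inequivalent irreducible congruence
representations of $\Gamma$, and let $v_n$ be a unit vector fixed by
$\rho_n(\Gamma_0)$. Then for each $\gamma\in\Gamma\setminus\Gamma_0$,
$$
\langle\rho_n(\gamma)v_n,v_n\rangle\to0\qquad\mbox{as } n\to\infty .
$$
\end{theorem}

\paragraph{Proof.}
Lift $\gamma$ to $SL_2(\ZZ[i])$. For each prime $p$ put
$$
L_p=SL_2(\ZZ[i]\otimes\ZZ_p),\qquad H_p=SL_2(\ZZ_p),\qquad H_p'=\gamma H_p\gamma^{-1},
$$
and let $L$, $H$, $H'$ be the products over all $p$. Let $P$ and $P'$ be the
operators of averaging over $H$ and $H'$. The inner product in the theorem is bounded
by the norm of $PP'$ in $\rho_n$.

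By Lemma~\ref{groups}(2), each $\rho_n$ extends to the closure in $L$ of the preimage
of $\Gamma$. This closure contains $H$ and $H'$. By Frobenius reciprocity, the
$\rho_n$ occur as mutually orthogonal subspaces of $L^2(L)$. So it suffices to show
that $PP'$ is a compact operator on $L^2(L)$.

Now $PP'$ is the tensor product of the corresponding operators $P_pP_p'$ on the
spaces $L^2(L_p)$. Write $L^2_0(L_p)$ for the functions of mean zero. Then $L^2(L)$ is
the orthogonal sum of the spaces $\bigotimes_{p\in I}L^2_0(L_p)$, over finite sets
$I$ of primes. It therefore suffices to prove two assertions.
\begin{itemize}
\item[(i)] Each $P_pP_p'$ is compact.
\item[(ii)] The norm of $P_pP_p'$ on $L_0^2(L_p)$ tends to $0$ as $p\to\infty$.
\end{itemize}

Let ${\bf L}$, ${\bf H}$, ${\bf H}'$ be the underlying connected algebraic groups over
${\mathbb Q}$, of dimensions $6$, $3$, $3$. By Lemma~\ref{groups}(1), the groups
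${\bf H}(\RR)$ and ${\bf H}'(\RR)$ stabilize different circles, so their Lie algebras
differ. Since ${\mathfrak{sl}}_2(\RR)$ is a maximal real subalgebra of
${\mathfrak{sl}}_2({\mathbb C})$, the groups ${\bf H}$ and ${\bf H}'$ generate
${\bf L}$. By \cite[Proposition 2.2]{Bo91}, for some $m$ the product map
$$
\Phi:({\bf H}\times{\bf H}')^m\to{\bf L}
$$
is dominant. It is then a submersion outside a proper closed subvariety $Z$.

The operator $(P_pP_p')^m$ is convolution with the image $\omega_p$ of Haar measure
under $\Phi$. Also $(P_pP_p')^mP_p$ is the $m$-th power of the positive operator
$(P_pP_p')(P_pP_p')^*$. So it is enough to prove (i) and (ii) for convolution with
$\omega_p$.

The $p$-adic points of $Z$ form a null set, so $\omega_p$ is absolutely continuous.
Convolution with an integrable function on a compact group is compact. This gives (i).

For large $p$, write $\omega_p=\omega'+\omega''$, where $\omega''$ comes from the points
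whose reduction modulo $p$ lies in $Z$. The mass of $\omega''$ is $O(1/p)$. By Hensel's
lemma, $\Phi$ maps the uniform measure on any other residue class to the uniform measure
on a residue class of $L_p$. Outside $Z$, the fibers of $\Phi$ modulo $p$ have dimension
$6m-6$ and bounded degree, so they have $O(p^{6m-6})$ points. Thus $\omega'$ has a density
that is $O(1)$ and factors through $SL_2(\ZZ[i]/p)$.

The last group is $SL_2({\mathbb F}_p)^2$ or $SL_2({\mathbb F}_{p^2})$, and its nontrivial
irreducible representations have dimension at least $(p-1)/2$. By the Plancherel formula,
convolution with $\omega'$ has norm $O(p^{-1/2})$ on $L^2_0(L_p)$. This gives (ii).\bsq

\section{The Spectral Gap and Equidistribution}

\paragraph{Proof of Theorem \ref{main}.}
(1) Let $E_q$ be the span of the square-integrable eigenfunctions on $X_q$ with eigenvalue
at most $\lambda_*$, and let $E$ be the union of the $E_q$. Each $E_q$ has finite dimension
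and is invariant under $\Gamma$. An irreducible representation that is trivial on $\sA(q)$
has its isotypic component in $E$ contained in $E_q$.

Suppose that $E$ has infinite dimension. It then contains infinitely many inequivalent
irreducible representations, each of which can be taken inside one eigenspace. Evaluation
at a point is a linear functional on such a subspace. Passing to the duals, we obtain
inequivalent irreducible congruence representations $(\rho_n,V_n)$ and functions
$u_n:\HH^3\to V_n$ with
$$
u_n\circ\gamma=\rho_n(\gamma)u_n\ \ (\gamma\in\Gamma),\qquad
\Delta u_n=\lambda_nu_n,\qquad 0\le\lambda_n\le\lambda_*,\qquad\int_\sP|u_n|^2=1 .
$$
Green's formula on a cover $X_q$ gives $\int_\sP|\nabla u_n|^2=\lambda_n$. Hence
$Q(u_n)\le-\epsilon$, where $\epsilon=975/1024-\lambda_*>0$.

Let $\Pi_n$ be the orthogonal projection of $V_n$ onto its $\Gamma_0$-fixed vectors. Then
$$
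Q(u_n)=Q(\Pi_nu_n)+Q(u_n-\Pi_nu_n).
$$
By Lemma~\ref{groups}(2) and Theorem~\ref{cell}, the last term is nonnegative.
Lemma~\ref{crude} now gives $\int_\sK|\Pi_nu_n|^2\ge\epsilon/2$. So there are points
$p_n\in\sK$ with $|\Pi_nu_n(p_n)|\ge c$, where $c>0$ does not depend on $n$. Let $v_n$ be
the unit vector in the direction of $\Pi_nu_n(p_n)$, and put
$$
\phi_n=\langle u_n,v_n\rangle .
$$
This is a $\Gamma_0$-invariant scalar eigenfunction on $\HH^3$, with $\phi_n(p_n)\ge c$ and
$|\phi_n|\le|u_n|$. The $\phi_n$ are bounded in $L^2$ on each compact set. By elliptic
regularity, a subsequence converges locally uniformly to a $\Gamma_0$-invariant eigenfunction
$\phi\ne0$, whose eigenvalue is at most $\lambda_*$.

Let $\gamma_1,\ldots,\gamma_l$ represent distinct cosets in $\Gamma_0\backslash\Gamma$. By
Theorem~\ref{orth}, the Gram matrix of the vectors $\rho_n(\gamma_j^{-1})v_n$ tends to the
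identity. Therefore
$$
\sum_{j=1}^l\int_{\gamma_j\sP}|\phi_n|^2
=\int_\sP\sum_{j=1}^l\big|\langle u_n,\rho_n(\gamma_j^{-1})v_n\rangle\big|^2\le1+o(1).
$$
Letting $n\to\infty$ and then exhausting the cosets, we find that
$\phi\in L^2(\Gamma_0\backslash\HH^3)$. But the spectrum of $\Gamma_0\backslash\HH^3$ lies in
$[1,\infty)$. Indeed, for a compactly supported function $u$ on this space, the substitution
$w=u\cosh t$ gives
$$
\int\big(|\nabla u|^2-|u|^2\big)\,d{\rm vol}\ \ge\ \int|w_t|^2\,dt\,dA\ \ge\ 0 .
$$
This contradiction proves (1).

(2) By (1) we have $E=E_{q_0}$ for some even $q_0$. Let $q$ be prime to $q_0$, and let
$\phi\in E_q$ be an eigenfunction. Then $\phi$ is invariant under both $\sA(q)$ and
$\sA(q_0)$. Each product $\bU=\bS_i\bS_j$ with $i\ne j$ is parabolic, so $(\bU-\bI)^3=0$. As
$q$ is odd, the binomial theorem gives $\bU^q\in\sA(q)$ and $\bU^{2q_0}\in\sA(q_0)$. So $\phi$
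is invariant under all these products.

It follows that $\phi-\phi\circ\bS_1$ is odd under each $\bS_j$. It therefore vanishes on the
boundary of the fundamental polyhedron of $\sA$. If it were nonzero, extending it by zero from
this polyhedron would give a function on $\HH^3$ with Rayleigh quotient less than $1$. That is
impossible, so $\phi\in E_1$.\bsq

\paragraph{Proof of Theorem \ref{count}.}
Take $q_0$ from Theorem~\ref{main}, with $\lambda_*=1-0.22^2=0.9516$. The Descartes form has
matrix $\bI-\frac12\bo\bo^T$, and takes the value $-4$ at $\bo$. So $\bo$ determines a point
$o\in\HH^3$, and $|\bU|=4\cosh{\rm dist}(o,\bU o)$ for $\bU\in\sA$.

We may assume that $T$ is large. Let $\chi(r)=\psi(4T^{-1}\cosh r)$. This radial kernel defines
the operator $\hat\chi(\Delta)$ on $L^2(X_q)$, where
$$
\hat\chi(1-\varrho^2)=4\pi\int_0^\infty\chi(r)\,\frac{\sinh\varrho r}{\varrho}\,\sinh r\,dr .
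$$
The function $\chi$ is supported where $r=\log T+O(1)$, and each of its derivatives is bounded
independently of $T$. Estimating directly for bounded $\varrho$, and integrating by parts for
large imaginary $\varrho$, we get
$$
|\hat\chi(\lambda)|\le C\,T^{1.22}(1+\lambda)^{-2}\qquad(\lambda\ge\lambda_*).
$$

The left side of the asserted formula is the kernel of $\hat\chi(\Delta)$ at $(o,\bU_0o)$. The
main term is the contribution of the $\sA$-invariant functions. On their orthogonal complement
the spectrum lies in $[\lambda_*,\infty)$. By the Cauchy--Schwarz inequality, the error is at
most $CT^{1.22}$ times the kernel of $(1+\Delta)^{-2}$ on $X_q$ at $(o,o)$. Here we use that
this kernel has the same value at $(\bU_0o,\bU_0o)$, since $\sA(q)$ is normal in $\sA$. The
kernel of $(1+\Delta)^{-2}$ on $\HH^3$ is positive, and its sum over the orbit $\sA o$
converges. This sum bounds the value on $X_q$ for every $q$.\bsq

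\section{Appendix A. Bessel Functions}

We prove \eqref{gup} and \eqref{glow}.

\begin{lemma}
If $\alpha>\frac12$ then $g_\alpha$ is convex. If $0<\alpha<\frac12$ then $g_\alpha$ is
concave, and $g_\alpha(\tau)<\tau$.
\end{lemma}

\paragraph{Proof.}
Put $g=g_\alpha$ and $c=\alpha^2-\frac14$. Bessel's equation gives the first of the following
identities, and differentiation gives the others:
\begin{equation}\label{ode}
\tau g'=g^2+g-c-\tau^2,\qquad \tau g''=2gg'-2\tau,\qquad
\tau g'''=(2g-1)g''+2(g'^2-1).
\end{equation}
The asymptotic expansion $g=\tau+c/(2\tau)+O(\tau^{-2})$ may be differentiated. So the four
functions
$$
c(g-\tau),\qquad c(1-g'),\qquad 1+g',\qquad c\,g''
$$
are positive for large $\tau$. We claim, in this order, that each is positive on $(0,\infty)$.
For $1+g'$ with $c<0$, this follows from the second claim. In the other cases, \eqref{ode}
shows that at a zero of the function, $\tau$ times its derivative equals, respectively,
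$$
-c^2,\qquad-2c(g-\tau),\qquad-2(g+\tau),\qquad-2c(1-g')(1+g').
$$
By the earlier claims this is negative, which is impossible at the largest zero.\bsq\\

We use the tangent lines at $\tau=0.16$. The power series for $K_\alpha$ gives
$$
g_\alpha=\alpha-\frac12+
\frac{B\,(2\alpha\Sigma_++\tau\Sigma_+')-\tau\Sigma_-'}{\Sigma_--B\,\Sigma_+},\qquad
\Sigma_\pm=\sum_{n\ge0}\frac{(\tau^2/4)^n}{n!\,(1\pm\alpha)_n},\qquad
B=\Big(\frac\tau2\Big)^{2\alpha}\frac{(-\alpha)!}{\alpha!}.
$$
At $\tau=0.16$, the terms with $n\ge3$ contribute less than $10^{-6}$ to each entry below.
$$
\begin{array}{c|ccccc}
\alpha&B&\Sigma_-&\tau\Sigma_-'&\Sigma_+&\tau\Sigma_+'\\ \hline
\vartheta&0.65365&1.007198&0.014421&1.005778&0.011573\\
\nu&0.09299&1.022812&0.045739&1.003728&0.007465
\end{array}
$$
Hence
$$
0.0008<g_\vartheta(0.16)<0.0011,\qquad 0.3146<g_\nu(0.16)<0.3147 .
$$
By \eqref{ode}, the slope $\sigma:=g_\vartheta'(0.16)$ lies in $[1.33,\,1.34]$. So the tangent
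line to $g_\vartheta$ lies below $\sigma(\tau-0.159)$, and the lemma gives \eqref{gup}. Again by
\eqref{ode}, the tangent line to $g_\nu$ has slope greater than $0.758$, and its value at
$\tau=0$ is
$$
\nu^2-\tfrac14+0.16^2-g_\nu(0.16)^2>0.193 .
$$
Since $s+0.193>1.411$, the lemma gives \eqref{glow}.

\section{Appendix B. An Elementary Inequality}

\begin{lemma}
The function $S$ of \eqref{Sdef} satisfies $S(a)\ge0.0133\,M(a)$ for $-1\le a\le\frac12$.
\end{lemma}

\paragraph{Proof.}
We use $\xi=R_1^2/R_2^2\in[\frac{121}{361},1]$ as the variable. From $R_1^2=1.01-0.2a$ and
$R_2^2=1.81-1.8a$ we get $9R_1^2-R_2^2=7.28$, and so
$$
\frac1{R_1^2}=\frac{9-\xi^{-1}}{7.28},\qquad\frac1{R_2^2}=\frac{9\xi-1}{7.28},\qquad
\frac1{1-a}\le\frac{1.82}{R_2^2}=\frac{9\xi-1}4 .
$$
The last inequality gives $0.0133\,M(a)\le\ell:=0.0014+0.029\,\xi$. The first two, with
\eqref{ej}, give
$$
1.411\,c_1+0.12\,e_1-s\ge0.4696-\frac{0.096}\xi,\qquad
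1.411\,c_2-s\ge-0.5317+0.1657\,\xi .
$$
The function $R_1^2\,\xi^{2\kappa}=7.28\,\xi^{23/16}/(9\xi-1)$ has its minimum at
$\xi=\frac{23}{63}$, where it exceeds $0.748$. Since also $R_1\le1.1$ and $\xi\le1$, we have
$$
\xi^\nu e_2=\frac12R_1\,\xi^\kappa+\frac{0.095}{R_1}\,\xi^{\nu+1/2}
\ge0.432+0.086\,\xi^{\nu+1}.
$$
Adding these estimates yields
$$
(1+\xi^\nu)\big(S(a)-\ell\big)\ \ge\
F(\xi):=0.52-\frac{0.096}\xi-0.029\,\xi-0.5331\,\xi^\nu+0.147\,\xi^{\nu+1}.
$$
Now
$$
F(\tfrac{121}{361})>0.003,\qquad F(\tfrac23)>0.03,\qquad F(1)>0.008,
$$
and for $0<\xi\le1$ we have $F''(\xi)\le(0.29\,\xi-0.192)\,\xi^{-3}\le0.1$. The two intervals
between these three points have length at most $\frac13$. On each of them, therefore,
$$
F\ \ge\ 0.003-\tfrac18\cdot0.1\cdot\tfrac19\ >\ 0.\bsq
$$

\end{document}
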